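\documentclass[leqno,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Gauss}{\mathbb{Z}[\sqrt{-1}]}
\newcommand{\M}{\mathcal{M}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\D}{\mathfrak{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\udim}{\overline{\dim}_{\mathrm M}}
\newcommand{\ldim}{\underline{\dim}_{\mathrm M}}
\newcommand{\widim}{\mathrm{Widim}}
\newcommand{\Frac}{\operatorname{Frac}}

\begin{document}

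\title{Brody curves and the Fujita invariant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how much mean dimension a system of Brody curves in an arbitrary projective variety can carry per unit of energy density. The answer is twice the largest Fujita invariant of a subvariety, and the same formula holds after the curves in a Zariski closed subset are discarded. This is a counterpart of the Batyrev--Manin conjecture for entire curves. We also obtain an exact formula for the metric mean dimension of the whole space of Brody curves in a smooth hypersurface of low degree. The main point is to count deformations that may be obstructed.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main results}
Let $f:\C\to\C P^N$ be holomorphic, with a holomorphic lift $\tilde f:\C\to\C^{N+1}\setminus\{0\}$. Put
\[ |df|^2:=\frac1{2\pi}\Delta\log|\tilde f|. \]
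This is the density of the pull-back of the Fubini--Study form in the class of $L:=\mathcal O(1)$. One calls $f$ a Brody curve if $|df|\le1$ everywhere. For a projective variety $X\subset\C P^N$, possibly singular or reducible, let $\M(X)$ be the set of Brody curves in $X$. It is compact for locally uniform convergence, and $\C$ acts on it by translations.

By a \emph{system} we mean a non-empty closed invariant subset $\X\subset\M(X)$. It has a mean dimension $\dim(\X:\C)$, which counts real parameters per unit area, and an energy density
\[ \rho(\X):=\lim_{R\to\infty}\frac1{R^2}\sup_{f\in\X}\int_{[0,R]^2}|df|^2 . \]
The latter is also the supremum of the energy densities of the members of $\X$ \cite{T-energy}. We write $\rho(X):=\rho(\M(X))$.

Gromov \cite{Gromov} began the study of these systems. Matsuo and Tsukamoto \cite{MT} proved the lower bound in the formula
\begin{equation}\label{eq:PN}
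\dim(\M(\C P^N):\C)=2(N+1)\rho(\C P^N),
\end{equation}
and obtained equality for $N=1$. Tsukamoto \cite{T-Inv} proved the upper bound for all $N$. Both papers use the positivity of $T\C P^N$ to show that deformations are unobstructed. In a general variety the linearized equation can have too many solutions, while its index can be too small. We find the number that replaces $N+1$.

Let $Y\subset\C P^N$ be irreducible of positive dimension, with a resolution $\tilde Y$. Its \emph{Fujita invariant} is
\[ a(Y):=\min\{t\ge0\mid K_{\tilde Y}+tL\text{ is pseudo-effective}\}. \]
It is independent of the resolution and is at most $\dim Y+1$. By \cite{BDPP}, it is positive exactly when $Y$ is uniruled. For a Zariski closed subset $Z\subsetneq X$ set
\[ \bar a(X,Z):=\sup\{a(Y)\mid Y\subset X,\ Y\not\subset Z\},\qquad \bar a(X):=\bar a(X,\emptyset), \]
where an empty supremum is $0$.

\begin{theorem}\label{thm:main}
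Let $X\subset\C P^N$ be a projective variety and $Z\subsetneq X$ a Zariski closed subset. Every system $\X\subset\M(X)\setminus\M(Z)$ satisfies
\[ \dim(\X:\C)\le 2\,\bar a(X,Z)\,\rho(\X). \]
Moreover there is $e_0>0$ such that, for all $0\le e\le e_0$,
\[ \max\{\dim(\X:\C)\mid \X\subset\M(X)\setminus\M(Z),\ \rho(\X)\le e\}=2\,\bar a(X,Z)\,e. \]
\end{theorem}

The restriction $e\le e_0$ comes only from the normalization $|df|\le1$. If systems with any Lipschitz constant are allowed, rescaling gives the formula for every $e$.

\begin{remark}\label{rem:dependence}
The inequality uses only published results. To show that it is attained for every $X$, we use a recent preprint of Xu \cite{Xu} on rational curves in singular Fano varieties. That preprint is not needed when $\bar a(X,Z)$ is attained by a curve, by a surface, or by a smooth $Y$ with $-K_Y$ proportional to $L$. It is not used in Corollary \ref{cor:Gromov} or in Theorem \ref{thm:Fano}.
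\end{remark}

Batyrev and Manin \cite{BM} conjectured that, outside a proper closed subset, the Fujita invariant is the growth exponent of the number of rational points of bounded height. Hacon and Jiang \cite{HJ} showed that, in a uniruled variety $X$, the subvarieties with $a(Y)>a(X)$ lie in a proper closed subset. So Theorem \ref{thm:main} gives the corresponding law for Brody curves, with energy in the role of the logarithmic height.

\begin{corollary}\label{cor:BM}
Let $X$ be irreducible and uniruled. For every sufficiently large Zariski closed $Z\subsetneq X$, the largest value of $\dim(\X:\C)/\rho(\X)$ over systems $\X\subset\M(X)\setminus\M(Z)$ with $\rho(\X)>0$ is $2a(X)$.
\end{corollary}

\begin{example}
On a smooth cubic surface the largest ratio is $4$. It drops to $2$ when the curves contained in the $27$ lines are discarded.
\end{example}

Since $\bar a(\C P^N)=N+1$, the next corollary contains the upper bound in \eqref{eq:PN}. Its second assertion was conjectured by Gromov; see \cite[Section 6]{T-ETDS}, where it is shown to fail for a non-K\"ahler manifold.

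\begin{corollary}\label{cor:Gromov}
We have $\dim(\M(X):\C)\le2\bar a(X)\rho(X)$. The mean dimension of $\M(X)$ is positive if and only if $X$ contains a rational curve.
\end{corollary}

For the metric mean dimension (Section \ref{sec:review}), the formula \eqref{eq:PN} itself extends to non-homogeneous targets.

\begin{theorem}\label{thm:Fano}
Let $X\subset\C P^N$ be a Fano manifold with $c_1(X)=\alpha\,c_1(L)$, and suppose that $a(Y)\le\alpha$ for all $Y\subset X$. Then
\[ \udim(\M(X):\C)=\ldim(\M(X):\C)=2\alpha\,\rho(X). \]
\end{theorem}

By \cite{Hase-Liu}, the hypothesis holds for every smooth hypersurface of degree $d$ when $N$ is large compared with $d$. The value is then $2(N+1-d)\rho(X)$. We do not determine whether the topological mean dimension of $\M(X)$ has the same value.

\subsection{Upper and lower bounds}
The results above follow from four statements. The first is the heart of the paper. Its second part extends the Ruelle inequality of Tsukamoto \cite{T-rd} from $\C P^N$ to all projective varieties.

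\begin{theorem}\label{thm:upper}
Let $X$ and $Z$ be as in Theorem \ref{thm:main}.

\noindent
(i) Every system $\X\subset\M(X)\setminus\M(Z)$ satisfies $\udim(\X:\C)\le2\bar a(X,Z)\rho(\X)$.

\noindent
(ii) If $\mu$ is an invariant probability measure on $\M(X)$ with $\mu(\M(Z))=0$, then its upper rate distortion dimension is at most $2\bar a(X,Z)\int|df|^2(0)\,d\mu(f)$.
\end{theorem}

A map $u:\C P^1\to U$ to a smooth variety of positive dimension is \emph{very free} if $u^*TU$ is ample. Call $(U,p,u)$ a \emph{test curve} for $(X,Z)$ if $U$ is smooth and quasi-projective, $p:U\to X$ is a morphism, and $u$ is a very free curve through a point of $U\setminus p^{-1}(Z)$ at which $p$ is an immersion. Its \emph{slope} is $\deg u^*TU/\deg (p\circ u)^*L$.

\begin{theorem}\label{thm:lower}
If $(X,Z)$ has a test curve of slope $\alpha$, then for every small $e>0$ there is a system $\X\subset\M(X)\setminus\M(Z)$ with $\rho(\X)=e$ and $\dim(\X:\C)\ge2\alpha e$.
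\end{theorem}

\begin{proposition}\label{prop:test}
If $\bar a(X,Z)>0$, there is a test curve of slope $\bar a(X,Z)$.
\end{proposition}

\begin{theorem}\label{thm:index}
If $X$ is smooth and $c_1(X)=\alpha\,c_1(L)$ with $\alpha>0$, then $\ldim(\M(X):\C)\ge2\alpha\rho(X)$.
\end{theorem}

\begin{proof}[Proof of the main results, assuming these four statements]
Mean dimension is at most metric mean dimension. So Theorem \ref{thm:upper} gives the inequality in Theorem \ref{thm:main}. It is attained by Theorem \ref{thm:lower} and Proposition \ref{prop:test}, or by a constant curve if $\bar a(X,Z)e=0$. If $X$ has no rational curve, then $\bar a(X)=0$. Otherwise the normalization of a rational curve is a test curve of positive slope. This gives Corollary \ref{cor:Gromov}. Theorem \ref{thm:Fano} follows from Theorems \ref{thm:upper} and \ref{thm:index}.
\end{proof}

Theorem \ref{thm:upper} is proved by estimating covering numbers, as in \cite{T-Inv}, but we do not linearize around the given curves. We first show that a large separated set of curves produces a large holomorphic family of approximate solutions. This step is in the spirit of Yomdin \cite{Yomdin}, but the estimates have to be polynomial in the number of variables. We then fix the values of the family on a sparse set, and show that what remains sweeps out algebraic varieties. This is modeled on the algebraicity theorems of Bost \cite{Bost} and Bogomolov--McQuillan \cite{BMcQ}. Finally, twisted pluricanonical forms on these varieties bound the number of parameters. For compact curves, Fujita invariants and foliations were used to control moduli spaces by Lehmann--Tanimoto \cite{LT} and Lehmann--Riedl--Tanimoto \cite{LRT}.

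\section{Some preliminaries}

We write $D_r(z)$ for the closed disc of radius $r$ about $z$, and $D_r:=D_r(0)$. For a ball $B$, the concentric ball with $c$ times its radius is $cB$. The letter $C$ denotes constants independent of the large parameter $R$ and of the curves.

\subsection{Review of mean dimension}\label{sec:review}
Give $\C P^N$ the distance $d([u],[v])=|u\wedge v|/(|u||v|)$, and put $d_R(f,g):=\max_{z\in[0,R]^2}d(f(z),g(z))$. Let $\widim_\eps(\X,d_R)$ be the least dimension of a polyhedron to which $\X$ maps continuously with fibers of diameter at most $\eps$. Then
\[ \dim(\X:\C)=\lim_{\eps\to0}\lim_{R\to\infty}R^{-2}\,\widim_\eps(\X,d_R). \]
A closed ball of radius greater than $\eps$ in a real $n$-dimensional normed space has $\widim_\eps=n$ \cite{Gromov}.

Let $\#(\X,d_R,\eps)$ be the least number of sets of diameter at most $\eps$ covering $\X$. By subadditivity,
\begin{equation}\label{eq:inf}
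S(\X,\eps):=\lim_{R\to\infty}\frac{\log\#(\X,d_R,\eps)}{R^2}=\inf_{R\ge1}\frac{\log\#(\X,d_R,\eps)}{R^2}.
\end{equation}
The upper and lower limits of $S(\X,\eps)/|\log\eps|$ as $\eps\to0$ are the metric mean dimensions $\udim(\X:\C)$ and $\ldim(\X:\C)$. Lindenstrauss and Weiss proved that $\dim(\X:\C)\le\ldim(\X:\C)$; see \cite{LW,T-Inv}.

The upper rate distortion dimension of $\mu$ is $\limsup_{\eps\to0}\mathcal R(\mu,\eps)/|\log\eps|$, where $\mathcal R$ is the rate distortion function for $d_1$ \cite{T-rd}. We need only the following consequence of its subadditivity. If $\mathcal P$ is a finite Borel partition into sets of $d_R$-diameter at most $\eps$, and $H_\mu(\mathcal P)$ is its Shannon entropy, then
\begin{equation}\label{eq:rd}
\mathcal R(\mu,2\eps)\le H_\mu(\mathcal P)/(R-1)^2.
\end{equation}

\subsection{Potentials and sampling}
For a Brody curve $f$ and large $R$ put
\[ \varphi_f(z):=\int_{D_{10R}}\log\frac{|z-w|}{R}\,|df|^2(w)\,dA(w). \]
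Since $\Delta\varphi_f=2\pi|df|^2$ inside $D_{10R}$, there is a holomorphic lift of $f$ there with $|\tilde f|=e^{\varphi_f}$. We always use such a lift. From $|df|\le1$ we get, for $z,z+\zeta\in D_{10R}$,
\begin{equation}\label{eq:potential}
\begin{gathered}
|\varphi_f(z)|\le CR^2,\qquad|\nabla\varphi_f(z)|\le CR,\\
|\varphi_f(z+\zeta)-\varphi_f(z)-\nabla\varphi_f(z)\cdot\zeta|\le C(1+|\zeta|^2)\log R.
\end{gathered}
\end{equation}
For the last bound, integrate $|\log|1-\zeta/w|+\mathrm{Re}(\zeta/w)|$, which is $O(|\zeta/w|^2)$ for $|w|\ge2|\zeta|$.

\begin{lemma}\label{lem:sampling}
Let $\Gamma\subset\C$ be a sufficiently fine square lattice, and put $\Gamma_R:=\Gamma\cap[-\sqrt R,R+\sqrt R]^2$. All Brody curves $f,g$ satisfy
\[ d_R(f,g)\le C\max_{\lambda\in\Gamma_R}d(f(\lambda),g(\lambda))+2^{1-\sqrt R}. \]
\end{lemma}

\begin{proof}
On $D_1(z)$, local potentials give lifts of $f$ and $g$ with norms between $C^{-1}$ and $C$. Apply the Cauchy estimate to their exterior product. If $\lambda$ is a lattice point nearest to $z$ and the mesh is small, we get
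\[ d(f(z),g(z))\le C\,d(f(\lambda),g(\lambda))+\tfrac12\max_{D_1(z)}d(f,g). \]
Iterate this $\lfloor\sqrt R\rfloor$ times.
\end{proof}

We fix such a $\Gamma$.

\subsection{Two inequalities independent of the dimension}

\begin{lemma}\label{lem:balls}
Let $h,h_1,h_2$ be holomorphic and bounded by $1$ on a ball $B\subset\C^n$.

\noindent
(i) If $B'\subset\frac12B$ is a ball whose radius is $s$ times that of $B$, then
\[ \sup_{\frac12B}|h|\le\big(\sup_{B'}|h|\big)^{\log(5/4)/\log(2/s)}. \]

\noindent
(ii) $\sup_B|h_1h_2|\ge\big(\sup_{\frac12B}|h_1|\,\sup_{\frac12B}|h_2|\big)^3$.
\end{lemma}

\begin{proof}
The complex line through two points of $\frac12B$ meets $B$ in a disc, and both points lie in the concentric disc of half the radius. For (i), let one point be the center of $B'$. Move it to $0$ by a conformal map onto the unit disc. The other point then has modulus at most $4/5$, and the image of $B'$ contains the disc of radius $s/2$. Apply the three circles theorem.

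For (ii), the Poisson kernel at either point is at least $1/3$. So the boundary mean of $-\log|h_i|\ge0$ is at most three times its value at the $i$-th point. Add the two inequalities.
\end{proof}

\section{Proof of Theorem \ref{thm:upper}}

In Sections 3--5 the accuracy is tied to the size of the square:
\[ \eps:=\exp(-(\log R)^2). \]
This is permitted by \eqref{eq:inf} and \eqref{eq:rd}. With this choice, factors $\exp(CR^2\log R)=\eps^{-o(R^2)}$ do not affect our counts. We deduce the theorem from two propositions, which are proved in the next two sections.

\begin{proposition}\label{prop:family}
Fix $C_0\ge1$ and $\kappa>0$, and let $R$ be large. Let $\Phi:\C^M\to\C^{M'}$ be a polynomial map of degree at most $C_0$, with $M\le C_0R^2$, $M'\le R^{C_0}$, coefficients bounded by $\exp(R^{C_0})$, and $\Phi_i(x)=x_i$ for $i\le M$. Let $M_0\le M$ and $D\ge0$. Suppose that $\{|\Phi|\le R^{C_0}\}$ contains $\eps^{-2D}$ points whose projections to the first $M_0$ coordinates are at mutual distance at least $\eps/C_0$.

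Then there are $I\subset\{1,\dots,M_0\}$ with $|I|\ge D-\kappa R^2$ and a polynomial map $x:\C^I\to\C^M$ of degree at most $R^C$ such that
\[ |\Phi(x(t))|\le R^C\quad(|t|\le1),\qquad x_i(t)=x_i(0)+\eps^2t_i\quad(i\in I). \]
Here $C$ depends only on $C_0$.
\end{proposition}

Fix finitely many forms $F_i$ defining $X$ and $H_i$ defining $Z$ in $\C P^N$, all of one degree $k_0$. If $Z$ is empty, the $H_i$ have no common zero.

\begin{definition}\label{def:family}
Let $f\in\M(X)$ and $\varphi=\varphi_f$. An \emph{approximate family} with constant $C_1$ consists of a set $I\subset\Gamma_R\times\{0,\dots,N\}$ and a polynomial map $G:\C^I\times\C\to\C^{N+1}$ of degree at most $R^{C_1}$, with the following properties for all $|t|\le1$.

\noindent
(i) For $z\in D_{3R}$ we have $|G(t,z)|\le R^{C_1}e^{\varphi(z)}$ and $|F_i(G(t,z))|\le e^{-R/2}e^{k_0\varphi(z)}$.

\noindent
(ii) For each $(\lambda,a)\in I$ there are an index $b$ and $c\in\C$, independent of $t$, with
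\[ |G_b(t,\lambda)|\ge R^{-C_1}e^{\varphi(\lambda)},\qquad
\Big|\frac{G_a(t,\lambda)}{G_b(t,\lambda)}-c-\eps^2t_{\lambda,a}\Big|\le e^{-R/2}. \]

\noindent
(iii) For each $(\lambda,a)\in I$ there are $w\in D_2(\lambda)$ and $i$, independent of $t$, with $|H_i(G(t,w))|\ge R^{-C_1}e^{k_0\varphi(w)}$.
\end{definition}

\begin{proposition}\label{prop:bound}
Fix $\alpha>\bar a(X,Z)$, $\kappa>0$ and $C_1$. For large $R$, every approximate family with constant $C_1$ satisfies
\[ |I|\le\alpha\int_{[0,R]^2}|df|^2+\kappa R^2. \]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:upper}]
Fix $\alpha>\bar a(X,Z)$ and $\kappa>0$. The continuous function
\[ \eta(f):=\max_i\max_{D_1}|H_i(\tilde f)|/|\tilde f|^{k_0} \]
vanishes exactly on $\M(Z)$. Call $\lambda\in\Gamma_R$ \emph{good} for $f$ if $\eta(f(\cdot+\lambda))\ge1/R$. Let $\mathrm{bad}(f)$ be the number of other points of $\Gamma_R$.

\emph{Step 1: types.} For a good $\lambda$, choose an index $b(\lambda)$ of a largest coordinate of $\tilde f(\lambda)$. Choose also a point $w_\lambda\in R^{-2}\Gauss\cap D_2(\lambda)$ and one of the equations $H_\lambda$ of $Z$ with $|H_\lambda(\tilde f(w_\lambda))|\ge|\tilde f(w_\lambda)|^{k_0}/(2R)$. Always take the first choice in a fixed order.

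The \emph{type} of $f$ consists of its good points, these choices, and the integer parts of $\varphi_f$ on $\Gauss\cap D_{5R}$. The types partition $\M(X)$ into at most $\exp(CR^2\log R)$ Borel sets. Fix one such set $\mathcal C$ and any $f\in\mathcal C$, and put $\varphi=\varphi_f$. By \eqref{eq:potential},
\[ |\varphi_g-\varphi|\le C\log R\quad\text{on }D_{4R}\qquad(g\in\mathcal C). \]

\emph{Step 2: a polynomial model.} We have $|\tilde g|\le e^{CR^2}$ inside $D_{10R}$. So for any prescribed $C'$, the Taylor polynomial of $\tilde g$ of a suitable degree $n=O(R^2)$ approximates it within $e^{-C'R^2}$ on $D_{4R}$. Take $C'$ large.

Introduce variables $x=(y,v,c)$, where $y=(y_{\lambda,a})$ and $v=(v_\lambda)$ are indexed by good $\lambda$ and $a\ne b(\lambda)$, and $c=(c_0,\dots,c_n)$ with $c_j\in\C^{N+1}$. Put $P(z)=e^{R^3}\sum c_jz^j$. Let the components of $\Phi$ be those of $x$, followed by
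\begin{gather*}
e^{-\varphi(w)}P(w),\qquad e^{R-k_0\varphi(w)}F_i(P(w))\qquad(w\in R^{-4}\Gauss\cap D_{4R}),\\
e^{R-\varphi(\lambda)}\big(P_a(\lambda)-y_{\lambda,a}P_{b(\lambda)}(\lambda)\big),\\
e^{R}\big(v_\lambda e^{-\varphi(\lambda)-k_0\varphi(w_\lambda)}P_{b(\lambda)}(\lambda)H_\lambda(P(w_\lambda))-1\big).
\end{gather*}
Each $g\in\mathcal C$ gives a point with $|\Phi|\le R^C$. Indeed, take for $P$ the Taylor polynomial of $\tilde g$, for $y=y(g)$ the affine coordinates of the points $g(\lambda)$, and for $v$ the solution of the last equations. The bounds on $\Phi$ required in Proposition \ref{prop:family} hold for a large constant $C_0$.

Let $\eps^{-2D}$ be the largest size of an $\eps/C_0$-separated subset of $y(\mathcal C)$. Apply Proposition \ref{prop:family}, with $y$ as the first $M_0$ coordinates. Let $G(t,\cdot)$ be the polynomial $P$ attached to $x(t)$.

This is an approximate family with a constant independent of $R$ and $\mathcal C$. The bounds on $P$ and $F_i(P)$ extend from the grid to $D_{3R}$, with the loss of a constant factor. To see this, apply Bernstein's inequality for polynomials of degree $O(R^2)$ on discs of radius $1/R$, where $\varphi$ varies by $O(1)$. This gives (i). The last components of $\Phi$, together with $|v_\lambda|\le R^C$ and (i), give the lower bounds in (ii) and (iii). The remaining components give the rest of (ii). Therefore Proposition \ref{prop:bound} yields $D\le\alpha\int_{[0,R]^2}|df|^2+2\kappa R^2$.

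\emph{Step 3: counting.} Cover $y(\mathcal C)$ by $\eps^{-2D}$ balls of radius $\eps/C_0$. At each point that is not good, record the value of the curve to accuracy $\eps/C_0$; there are $O(\eps^{-2N})$ possibilities. If $C_0$ was chosen large, Lemma \ref{lem:sampling} gives
\begin{equation}\label{eq:count}
\frac{\log\#(\mathcal C,d_R,\eps)}{|\log\eps|}\le2\alpha\int_{[0,R]^2}|df|^2+2N\,\mathrm{bad}(f)+5\kappa R^2\qquad(f\in\mathcal C).
\end{equation}

In case (i) of the theorem, $\eta$ has a positive minimum on $\X$. So $\mathrm{bad}=0$ on $\X$ for large $R$. Summing over the types that meet $\X$ and using \eqref{eq:inf}, we get $\udim(\X:\C)\le2\alpha\rho(\X)+5\kappa$.

In case (ii), $\int\mathrm{bad}\,d\mu\le CR^2\mu(\eta<1/R)=o(R^2)$. Refine the types by minimal covers. The entropy of the resulting partition is at most $CR^2\log R$ plus the mean of $\log\#(\mathcal C,d_R,\eps)$. Now apply \eqref{eq:rd} and \eqref{eq:count}.

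In both cases let $\kappa\to0$ and $\alpha\to\bar a(X,Z)$.
\end{proof}

\section{Proof of Proposition \ref{prop:family}}

We select $M$ components of $\Phi$ to serve as local coordinates. We then show that, at a typical point, a long jet of $\Phi$ is controlled in these coordinates.

Divide $x$ and $\Phi$ by $R^{C_0}$. Now $|\Phi|\le1$ at the given points, and their separation is $\sigma:=\eps R^{-C_0}/C_0$. The coefficients are bounded by $\exp(R^{C_0+1})$. It suffices to treat this normalization, since we can replace $t$ by $R^{-C_0}t$ at the end.

\subsection{Choice of coordinates}
For $\Sigma\subset\{1,\dots,M'\}$ with $|\Sigma|=M$, let $J_\Sigma$ be the Jacobian determinant of $\Phi_\Sigma=(\Phi_i)_{i\in\Sigma}$. Put
\[ \mathfrak m_\Sigma:=\int_{\C^M}|J_\Sigma|^2e^{-|\Phi|^2},\qquad I(\Sigma):=\Sigma\cap\{1,\dots,M_0\}. \]
By B\'ezout's theorem and a change of variables,
\begin{equation}\label{eq:Bezout}
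\mathfrak m_\Sigma\le\int|J_\Sigma|^2e^{-|\Phi_\Sigma|^2/2}\le(2\pi C_0)^M.
\end{equation}

Divide the first $M_0$ components of $\Phi$ by $\sigma$. The image of the resulting map is a closed complex submanifold of $\C^{M'}$, on which the given points are at mutual distance at least $1$. By Lelong's inequality, its intersection with the ball of radius $1/2$ about each of them has volume at least $(\pi/4)^M/M!$. On these balls $|\Phi|\le2$. The Cauchy--Binet formula gives
\[ \sum_\Sigma\sigma^{-2|I(\Sigma)|}\,\mathfrak m_\Sigma\ge\eps^{-2D}e^{-CR^2\log R}. \]
There are at most $e^{CR^2\log R}$ terms. Fix $\Sigma$ giving the largest one, and write $I,J,\mathfrak m$ for $I(\Sigma),J_\Sigma,\mathfrak m_\Sigma$. Using \eqref{eq:Bezout}, we obtain
\[ |I|\ge D-CR^2/\log R,\qquad \mathfrak m\ge e^{-R^3}. \]

Let $\nu$ be the probability measure with density $\mathfrak m^{-1}|J|^2e^{-|\Phi|^2}$. On $\{J\ne0\}$ let $\partial_i$ $(i\in\Sigma)$ be the coordinate vector fields for $\Phi_\Sigma$. For $j\notin\Sigma$ we have $\partial_i\Phi_j=\pm J_{\Sigma'}/J$, where $\Sigma'$ is obtained by exchanging $i$ for $j$. By maximality, $\int|\partial_i\Phi_j|^2d\nu\le\sigma^{-2}$.

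By \eqref{eq:Bezout}, the integral of $(1+|\Phi|)^3|J_{\Sigma'}|^2e^{-|\Phi|^2}$ over $\{|\Phi|>R^2\}$ is at most $e^{-R^4/4}$ for every $\Sigma'$. Since also $|\Phi|\ge|x|$, we conclude that
\begin{equation}\label{eq:typical}
\begin{gathered}
\nu(|\Phi|>R^2)+\nu(|J|<e^{-R^3})\le e^{-R},\\
\int(1+|\Phi|)^3|\partial_i\Phi|^2\,d\nu\le R^C\eps^{-2}.
\end{gathered}
\end{equation}

\subsection{Higher derivatives}
Put $m_*=\lceil R^{C_0+3}\rceil$. For $1\le m\le m_*$ consider the vector
\[ \mathbf j_m:=\big(\eps^{2l}\,\partial_{i_1}\cdots\partial_{i_l}\Phi\big)_{1\le l\le m,\ i_1,\dots,i_l\in\Sigma}. \]
The field $V_i=J\partial_i$ is polynomial, with cofactors as coefficients, and
\[ \partial_i(P/J^{2l})=(J\,V_iP-2lP\,V_iJ)/J^{2l+2}. \]
By induction, $J^{2m}\mathbf j_m$ is a polynomial vector of degree at most $R^C$, and the absolute values of all its coefficients sum to at most $\exp(R^C)$. Thus
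\[ u_m:=\log\big(e^{-4mR^3}+|J|^{4m}(1+|\mathbf j_m|^2)\big) \]
is smooth and plurisubharmonic on $\C^M$, and $|u_m|\le R^C(1+|x|)$.

Up to a constant, $(\partial_i\bar\partial_iu)|J|^2$ times the volume form equals $dd^cu\wedge\bigwedge_{l\in\Sigma\setminus\{i\}}dd^c|\Phi_l|^2$. The second factor is closed, and $e^{-|\Phi|^2}$ decreases rapidly. So Stokes' theorem and \eqref{eq:typical} give
\[ \int\partial_i\bar\partial_iu_m\,d\nu=\int u_m\big(|\langle\partial_i\Phi,\Phi\rangle|^2-|\partial_i\Phi|^2\big)\,d\nu\le R^C\eps^{-2}. \]
There are at most $R^C$ pairs $(i,m)$, and $R^C\eps\to0$. By Markov's inequality there is a point $x^0$ at which, for all $i$ and $m$,
\[ |\Phi|\le R^2,\quad|J|\ge e^{-R^3},\quad|\partial_i\Phi|^2\le\eps^{-3},\quad\partial_i\bar\partial_iu_m\le\eps^{-3}. \]

We claim that $|\mathbf j_m(x^0)|\le1$ for all $m\le m_*$. This is clear for $m=1$. Assume it for $m$, and put $\mathbf v=(1,\mathbf j_m,e^{-2mR^3}J^{-2m})$. At $x^0$ we have $|\mathbf v|^2\le3$. Since the first entry of $\mathbf v$ is constant,
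\[ |\partial_i\mathbf j_m|^2\le|\mathbf v\wedge\partial_i\mathbf v|^2=|\mathbf v|^4\,\partial_i\bar\partial_iu_m\le9\eps^{-3}. \]
Hence $|\mathbf j_{m+1}|^2=\eps^4\sum_i(|\partial_i\Phi|^2+|\partial_i\mathbf j_m|^2)\le10M\eps\le1$.

Let $\xi(t)$, $t\in\C^I$, be the germ with $\xi(0)=x^0$ and $\Phi_\Sigma(\xi(t))=\Phi_\Sigma(x^0)+\eps^2(t,0)$. By the claim, the term of degree $l$ in $\Phi\circ\xi$ has norm at most $|t|^l/l!$ for $1\le l\le m_*$. Let $x(t)$ be the Taylor polynomial of $\xi$ of degree $m_*$. Then $x_i(t)=x_i(0)+\eps^2t_i$ for $i\in I$.

For $|t|\le2$ we have $|x(t)|\le R^2+e^2$, so $|\Phi(x(t))|\le\exp(R^{C_0+2})$. By the Cauchy estimate, the terms of $\Phi\circ x$ of degree greater than $m_*$ contribute at most $1$ on $|t|\le1$. The other terms agree with those of $\Phi\circ\xi$. Therefore $|\Phi(x(t))|\le R^2+3$ for $|t|\le1$. \qed

\section{Study of approximate families: proof of Proposition \ref{prop:bound}}

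Suppose that the proposition is false. Then along a sequence $R\to\infty$ there are approximate families with
\begin{equation}\label{eq:excess}
|I|>\alpha\int_{[0,R]^2}|df|^2+\kappa R^2.
\end{equation}
We suppress the dependence on $R$ from the notation.

\subsection{Fixing values on sparse sets}\label{sec:slice}
Fix a large constant $s_0$ and put $\Pi=s_0\Gauss\cap D_{3R-1}$. For $j=0,\dots,N+1$ we construct a finite set $\Lambda_j\subset\C$, a closed ball $B_j\subset\C^I$, a subset $I_j\subset I$, and vector fields $\partial^j_i$ $(i\in I_j)$ on $B_j$. Begin with $\Lambda_0=\emptyset$, $B_0=\{|t|\le1/2\}$, $I_0=I$ and $\partial^0_i=\partial/\partial t_i$.

Suppose that level $j$ is given. For $1\le r\le N$, a \emph{$(j,r)$-minor} is an $(r+1)\times(r+1)$ minor $\delta$ of a matrix $(G,\partial^j_{i_1}G,\dots,\partial^j_{i_r}G)$. For $p\in\Pi$, let $\lambda(j,r,p)$ be a point of $D_1(p)$ that maximizes
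\begin{equation}\label{eq:generic}
z\mapsto e^{-(r+1)\varphi(z)}\max\{|\delta(t,z)|\mid t\in\tfrac12B_j,\ \delta\text{ a $(j,r)$-minor}\}.
\end{equation}
Obtain $\Lambda_{j+1}$ by adding all these points to $\Lambda_j$.

Consider the Jacobian matrix of $t\mapsto(G(t,\lambda))_{\lambda\in\Lambda_{j+1}}$. Among the minors whose size is its generic rank, choose one with the largest supremum on $\frac12B_j$. It is a polynomial of degree at most $R^C$. By Bernstein's inequality, its modulus is at least half of that supremum on a ball $B_{j+1}\subset\frac12B_j$ of radius at least $R^{-C}$. Let $I_{j+1}$ be the complement of its set of columns. By Cramer's rule, the kernel of the Jacobian matrix has a holomorphic frame on $B_{j+1}$ of the form
\[ \partial^{j+1}_i=\frac\partial{\partial t_i}+\sum_{i'\notin I_{j+1}}c_{ii'}(t)\frac\partial{\partial t_{i'}}\quad(i\in I_{j+1}),\qquad|c_{ii'}|\le2. \]
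These fields commute, because the kernel is involutive. This completes the construction.

Put $B=B_{N+1}$ and $I_*=\bigcap_jI_j$. We have $|I\setminus I_*|\le C_NR^2/s_0^2$, with $C_N$ depending only on $N$. We choose $s_0\ge3$ so that this is at most $\kappa R^2/2$.

\subsection{Choice of an origin}
Let $n_*(\lambda)$ be the number of $a$ with $(\lambda,a)\in I_*$. Consider the signed density
\[ \frac1\pi\sum_\lambda n_*(\lambda)1_{D_1(\lambda)}-\Big(\alpha|df|^2+\frac\kappa4\Big)1_{[-3\sqrt R,R+3\sqrt R]^2}. \]
By \eqref{eq:excess} its total mass is positive. So its logarithmic potential is continuous and tends to $+\infty$ at infinity. The potential is superharmonic outside the discs $D_1(\lambda)$ with $n_*(\lambda)>0$. Hence it attains its minimum in one of them, say $D_1(\lambda_0)$. Translate the plane so that this minimum is at $0$.

The mean of the potential on $|z|=\ell$ is at least its value at $0$. By Jensen's formula, for $1\le\ell\le\sqrt R$,
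\begin{equation}\label{eq:Jensen}
\sum_\lambda n_*(\lambda)\log^+\frac{\ell}{1+|\lambda|}\ge\alpha T(\ell)+\frac{\pi\kappa}8\ell^2-C\ell,
\end{equation}
where
\[ T(\ell):=\int\log^+\frac\ell{|w|}\,|df|^2(w)\,dA(w)\le\frac{\pi\ell^2}2 . \]
The term $C\ell$ accounts for replacing each disc $D_1(\lambda)$ by a point.

Subtract from $\varphi$ its affine part at $0$, and multiply $G$ by the corresponding exponential of a complex affine function. The inequalities of Definition \ref{def:family} and the construction of Section \ref{sec:slice} are unaffected. Now
\begin{equation}\label{eq:gauge}
|\varphi(z)|\le C(1+|z|^2)\log R\quad\text{on }D_{\sqrt R},
\end{equation}
and the mean of $\varphi$ on $|z|=\ell$ is $T(\ell)$.

\subsection{A ring in which the equations are exact}
We discard errors in the manner of Robinson's asymptotic numbers. Fix a non-principal ultrafilter on our sequence of $R$. Every assertion about sequences is understood to hold for a set of $R$ in the ultrafilter. In particular, a sequence with values in a fixed finite set may be regarded as constant. A sequence of numbers $c_R$ is called
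\begin{itemize}
\item \emph{limited} if $|c_R|\le R^\gamma$ for every $\gamma>0$;
\item \emph{moderate} if $|c_R|\le\exp(R^\gamma)$ for every $\gamma>0$;
\item \emph{negligible} if $|c_R|\le\exp(-R^\gamma)$ for some $\gamma>0$.
\end{itemize}
For functions these words refer to the supremum on a stated set. Note that $1/\eps$ is moderate, and that $e^{\pm\varphi}$ is moderate on $D_\ell$ for limited $\ell$.

Consider sequences of holomorphic functions $h$ on $cB\times D_{\sqrt R}$ satisfying $|h|\le A_RR^{k|z|^2}$. Here $c>0$ and $k$ are constants depending on the sequence, and $A_R$ is moderate. Call $h$ \emph{null} if it is negligible on $c'B\times D_1$ for some constant $c'>0$. Let $\A$ be the $\C$-algebra of such sequences modulo null ones. For an integer $k\ge0$, let $\A_k\subset\A$ consist of the classes having a representative with $|h|\le A_Re^{k\varphi}$. Then $\A_k\A_l\subset\A_{k+l}$ and $G_a\in\A_1$.

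By Lemma \ref{lem:balls}(i), a sequence negligible on $c'B\times D_1(\lambda)$ for one limited $\lambda$ is negligible on $\frac c2B\times D_\ell$ for every limited $\ell$. We use this freely.

\begin{lemma}\label{lem:ring}
The ring $\A$ is a domain. For limited $\lambda$, the element $z-\lambda$ is prime. It divides $h$ if and only if $h(\cdot,\lambda)$ is negligible on some $cB$.
\end{lemma}

\begin{proof}
Suppose that $h_1h_2$ is negligible on $cB\times D_1$. Rescale $t$ so that $cB$ is a unit ball, and apply Lemma \ref{lem:balls}(ii) on the unit ball in $(t,z)$. One factor is negligible on the half ball, and so it is null by Lemma \ref{lem:balls}(i). The divisibility criterion follows by forming $(h(t,z)-h(t,\lambda))/(z-\lambda)$. Primality then follows from Lemma \ref{lem:balls}(ii) in the variable $t$.
\end{proof}

\begin{lemma}\label{lem:zeros}
Let $\Lambda=\Lambda_R$ be finite sets whose points are separated by a fixed positive distance, with uniformly bounded multiplicities $n(\lambda)\in\mathbb Z_{\ge0}$. Suppose that for some constant $c_1>0$
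\[ \sum_{\lambda\in\Lambda}n(\lambda)\log^+\frac\ell{1+|\lambda|}\ge kT(\ell)+c_1\ell^2-C\ell\qquad(1\le\ell\le\sqrt R). \]
If $h\in\A_k$ is divisible by $(z-\lambda)^{n(\lambda)}$ for every limited sequence $\lambda\in\Lambda$, then $h=0$.
\end{lemma}

\begin{proof}
Take a representative with $|h|\le A_Re^{k\varphi}$ on $2cB\times D_{\sqrt R}$. Let $\theta(\ell)$ be the maximum of $|\partial_z^ih(t,\lambda)|$ over $t\in cB$, $\lambda\in\Lambda\cap D_\ell$ and $i<n(\lambda)$. For limited $\ell$ it is negligible, as we see by applying the hypothesis to the maximizing $\lambda$.

Let $\ell_R\le\sqrt R/2$ be the largest integer with $\theta(\ell_R)\le e^{-\ell_R}$. If $\ell_R$ were limited, then $\theta(\ell_R+1)$ would be negligible and greater than $e^{-\ell_R-1}$, which is impossible. So $\ell_R\ge R^{3\gamma}$ for some $\gamma>0$. Put $\ell=R^\gamma$. Then $\theta(\ell)\le e^{-\ell^3}$.

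For $t\in cB$, let $P$ be the Hermite interpolation polynomial of $h(t,\cdot)$ at the points of $\Lambda\cap D_\ell$, with the given multiplicities. There are $O(\ell^2)$ conditions at separated points. Hence $|P|\le\exp(-\ell^3+C\ell^2\log\ell)$ on $D_\ell$. In particular $P$ is negligible, and $|P|\le e^{k\varphi}$ on $D_\ell$.

Apply the Poisson--Jensen formula to $h-P$ on $D_\ell$ at a point $z\in D_1$. By \eqref{eq:gauge}, the Poisson integral of $\varphi$ is at most $T(\ell)+C\ell\log R$. The Green function at $(z,\lambda)$ is at least $\log^+\frac{\ell-1}{1+|\lambda|}$. Therefore
\[ \log|h-P|\le\log(A_R+1)-c_1\ell^2+C\ell\log R, \]
and $h$ is null.
\end{proof}

Let $\K$ be the field of quotients $h/h'$ with $h,h'$ in the same $\A_k$. By Definition \ref{def:family}(i), $F_i(G)=0$ in $\A$. By (iii) at $\lambda_0$, some $H_i(G)$ is non-zero. So $G$ defines a $\K$-point of $X\setminus Z$. We may assume $G_0\ne0$, and we put $x_a=G_a/G_0$.

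\subsection{Algebraicity}
Let $\D_j$ be the set of sequences $\partial^j_i$ with $i=i(R)\in I_j$. By the Cauchy estimate, its members are commuting derivations of $\A$ that preserve each $\A_k$ and $\K$.

Any relation $\sum_ag_a\,\partial h_a=0$ with $g_a,h_a\in\K$ that holds for all $\partial\in\D_j$ also holds for all $\partial\in\D_{j+1}$. Indeed, clear denominators and choose, for each $R$, the index $i$ giving the largest error on a fixed $cB\times D_1$. This largest error is negligible. A field of level $j+1$ is a combination of $O(R^2)$ fields of level $j$ with coefficients bounded by $2$, so its error is negligible too.

Let $r_j$ be the dimension of the $\K$-span of the functions $\partial\mapsto\partial x_a$ on $\D_j$. We have shown that $N\ge r_0\ge\dots\ge r_{N+1}$. Definition \ref{def:family}(ii) at $\lambda_0$ gives $r_{N+1}\ge1$. Fix $j\le N$ with
\[ r_j=r_{j+1}=:r. \]
For $h\in\K$ write $dh$ for the function $\partial\mapsto\partial h$ on $\D_j$, and let $K=\{h\in\K\mid dh=0\}$. Number the coordinates so that $dx_1,\dots,dx_r$ are independent.

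\begin{lemma}\label{lem:algebraic}
The field $K(x_1,\dots,x_N)$ has transcendence degree $r$ over $K$.
\end{lemma}

\begin{proof}
The elements $x_1,\dots,x_r$ are algebraically independent over $K$, since their differentials are independent. For the other inequality, let $h=(h_1,\dots,h_s)$ be monomials of degree at most $k$ in the $x_a$ that are linearly independent over $K$. It suffices to show that $s=O(k^r)$.

\emph{Step 1: a non-zero Wronskian.} Let $\K'$ be the subfield of those $g\in\K$ for which $dg$ is a combination $\sum_{a\le r}(\nabla_ag)\,dx_a$. It contains $K$ and all $x_a$. Since the members of $\D_j$ commute, $\sum_ad(\nabla_ag)\wedge dx_a=0$. By Cartan's lemma, the $\nabla_a$ are commuting derivations of $\K'$ into itself. Their field of constants is $K$. By the generalized Wronskian criterion, the rows $\nabla^\beta h$, $\beta\in\mathbb Z_{\ge0}^r$, have rank $s$.

Since $r_{j+1}=r$, there are $\xi_1,\dots,\xi_r\in\D_{j+1}$ for which $(\xi_ix_a)_{i,a\le r}$ is invertible. Relations pass from level $j$ to level $j+1$, so
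\begin{equation}\label{eq:chain}
\xi_ig=\sum_{a\le r}(\xi_ix_a)\nabla_ag\qquad(g\in\K').
\end{equation}
The span over $\Frac\A$ of the rows $\xi^\gamma(G_0^kh)$ contains $h$ and is stable under the $\xi_i$. By \eqref{eq:chain} it contains every $\nabla^\beta h$. Hence $s$ of these rows have a non-zero determinant $\mathrm{Wr}\in\A_{ks}$.

\emph{Step 2: its zeros.} Let $\lambda=\lambda(j,r,p)$ be limited, and let $\A_\lambda$ be the localization of $\A$ at the prime $z-\lambda$. Some $(j,r)$-minor is non-zero in $\A$. So it is not negligible on $B\times D_1(p)$, and the value of \eqref{eq:generic} at $\lambda$ is not negligible. By Lemmas \ref{lem:balls}(i) and \ref{lem:ring}, the minor attaining this value is a unit of $\A_\lambda$.

Renumber the coordinates, for this step only, so that this minor uses the rows $0,\dots,r$ and $G_0$ is a unit of $\A_\lambda$. This does not change $\K'$ or the homogeneous monomials $G_0^kh$. With the new $x_a$, $h$ and $\nabla_a$, formula \eqref{eq:chain} remains valid. By Cramer's rule, the $\nabla_a$ now preserve $\K'\cap\A_\lambda$.

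As $\lambda\in\Lambda_{j+1}$, we have $\xi_iG(t,\lambda)=0$. Thus $z-\lambda$ divides every $\xi_ix_a$. Also $\xi_i(z-\lambda)=0$. Induction with \eqref{eq:chain} gives
\[ \xi^\gamma(G_0^kh)=\sum_\beta b_{\gamma\beta}\nabla^\beta h,\qquad b_{\gamma\beta}\in(z-\lambda)^{|\beta|}\A_\lambda. \]
When we expand $\mathrm{Wr}$, only terms with $s$ distinct multi-indices $\beta$ survive. Let $n$ be the least total length of $s$ distinct elements of $\mathbb Z^r_{\ge0}$. Then $(z-\lambda)^n$ divides $\mathrm{Wr}$ in $\A_\lambda$, and hence in $\A$.

\emph{Step 3: comparison.} The points $\lambda(j,r,p)$ are separated and have density $s_0^{-2}$. Since $T(\ell)\le\pi\ell^2/2$ and $\mathrm{Wr}\neq0$, Lemma \ref{lem:zeros} forces $n\le s_0^2ks$. On the other hand $n\ge\frac s2((s/2)^{1/r}-1)$. Therefore $s=O(k^r)$.
\end{proof}

\subsection{Pluricanonical forms}
Choose a subfield $K_0\subset K$, finitely generated over $\C$, such that $K_0(x)$ has transcendence degree $r$ over it. Elements of $\K$ algebraic over $K$ lie in $K$. So we may assume that $K_0$ is algebraically closed in $K_0(x)$. Taking projective models of these two fields gives morphisms
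\[ \pi:W\to V,\qquad W\to X, \]
and a generic point $w\in W(\K)$. A general fiber of $\pi$ is irreducible of dimension $r$. It maps birationally onto a subvariety of $X$ that is not contained in $Z$.

Inside the space of rational relative $r$-forms, let $K_{\mathcal F}$ be the reflexive hull of the image of $\Omega^r_W$. This is the canonical sheaf of the foliation by fibers. We use two known results.

\smallskip
\noindent
(a) \emph{Toroidalization} \cite[Theorem 2.1]{AK}, \cite{ADK}. After projective birational modifications, $W$ and $V$ are smooth and $\pi$ is toroidal for simple normal crossing divisors $D_W$ and $D_V$.

\smallskip
\noindent
(b) \emph{Positivity} \cite[Proposition 4.1]{Druel}; see also \cite[Theorem 3.4]{CP}. Let $\Delta\ge0$ be a $\mathbb Q$-divisor on $W$. If, on a general fiber $F$, the pair $(F,\Delta|_F)$ is log canonical and $K_F+\Delta|_F$ has non-negative Kodaira dimension, then $K_{\mathcal F}+\Delta$ is pseudo-effective.

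\smallskip
We take a model as in (a). Then $\Omega_W(\log D_W)/\pi^*\Omega_V(\log D_V)$ is locally free, and its determinant contains $K_{\mathcal F}$. So near any point, every section of $K_{\mathcal F}$ is a regular multiple of a form
\begin{equation}\label{eq:log}
d\log y_1\wedge\dots\wedge d\log y_r,
\end{equation}
where the $y_a$ are regular and vanish only on $D_W$.

Choose a rational $\alpha_1$ with $\bar a(X,Z)<\alpha_1<\alpha$. Then $K_F+\alpha_1L$ is big. Applying (b) to a small multiple of a general member of a large multiple of $L$, we find that $K_{\mathcal F}+\alpha_1L$ is pseudo-effective.

Let $L'$ be very ample on $W$. Denote the coordinate sections of $L$ and $L'$ by $X_a$ and $X'_b$. The point $w$ has homogeneous coordinates $G'_b\in\A_q$ for some $q$, with $G_0'\ne0$, say. Adding a small multiple of $L'$ to $K_{\mathcal F}+\alpha_1L$ makes it big. So there are positive integers $m,m_1,m_2$ and a section
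\[ 0\ne\omega\in H^0(W,mK_{\mathcal F}+m_1L+m_2L'),\qquad m_1+qm_2<m\alpha. \]
Write $\omega=g\,(dx_1\wedge\dots\wedge dx_r)^m\,X_0^{m_1}{X'_0}^{m_2}$ with $g$ rational. For a tuple $\boldsymbol\partial=(\partial_1,\dots,\partial_r)$ in $\D_j$ put
\begin{equation}\label{eq:Theta}
\Theta(\boldsymbol\partial):=g(w)\,\det(\partial_ix_a)_{i,a\le r}^m\,G_0^{m_1}{G'_0}^{m_2}.
\end{equation}
The $\partial_i$ annihilate $K_0$, so they define vectors at $w$ tangent to the fiber. Thus $\Theta(\boldsymbol\partial)$ is the value of $\omega$ on these vectors, and any local expression of $\omega$ may be used to compute it.

Let $\B=\bigoplus_k\A_k$ be the external direct sum. It is a graded domain, in which $G$ has degree $1$ and $G'$ has degree $q$. Let $V^\circ$ be a non-empty affine open set over which $\pi$ is smooth. Choose a form $Q_0$ such that $W^\circ=\{Q_0(X')\ne0\}$ is non-empty and lies in $\pi^{-1}(V^\circ)\setminus D_W$, and such that $g$ is regular and $X_0X_0'\ne0$ on $W^\circ$. Let $Q$ be a large power of $G_0G_0'Q_0(G')$. Then $Q\ne0$, and $Q\Theta(\boldsymbol\partial)\in\B$ for every tuple. The degree of $\Theta(\boldsymbol\partial)$ is $m_1+qm_2$.

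The next lemma expresses that $\Theta$ has no poles. Since $\B$ need not be Noetherian, we test this with arbitrary valuations.

\begin{lemma}\label{lem:integral}
For every tuple $\boldsymbol\partial$ and every $n\ge1$, the element $Q\,\Theta(\boldsymbol\partial)^n$ is integral over $\B$.
\end{lemma}

\begin{proof}
Write $\Theta=\Theta(\boldsymbol\partial)$. Let $v$ be a valuation of $\Frac\B$, of any rank, that is non-negative on $\B$. We must show $v(Q\Theta^n)\ge0$. This is clear if $v(Q)=0$. Otherwise
\[ |h|:=\exp\big(-\sup\{s\in\mathbb Q\mid v(h)\ge s\,v(Q)\}\big) \]
is a multiplicative non-Archimedean seminorm on $\B$, bounded by $1$, with $|Q|=e^{-1}$. It is enough to prove that $|Q\Theta|\le|Q|$, because then $v(Q\Theta)\ge(1-1/n)v(Q)$.

The seminorm comes from a homomorphism $h\mapsto\bar h$ to a complete algebraically closed valued field $\Bbbk$. Let $\mathbb T=\Bbbk\langle u_1,\dots,u_r\rangle$ be the Tate algebra. It is factorial and its Gauss norm $\|\cdot\|$ is multiplicative \cite[Chapter 5]{BGR}. For $c\in\Bbbk$ with $0<|c|<1$, define a ring homomorphism
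\[ \iota:\B\to\mathbb T,\qquad\iota(h)=\sum_\gamma\overline{\partial^\gamma h}\;c^{|\gamma|}u^\gamma/\gamma!\,. \]
We have $\|\iota(h)\|\le1$, and $\iota$ carries $\partial_i$ to $\partial_i':=c^{-1}\partial/\partial u_i$. Since $\iota(Q)\ne0$, the point $w$ gives a point $w'\in W^\circ(\Frac\mathbb T)$. The element $\iota(\Theta)$ is the value of $\omega$ at $w'$ on the $\partial_i'$. The coordinates of $\pi(w')$ are annihilated by all $\partial_i'$, so $\pi(w')\in V^\circ(\Bbbk)$.

Let $\mathfrak q$ be a prime of height one in $\mathbb T$. By properness, $w'$ extends to a $\mathbb T_{\mathfrak q}$-point of $\pi^{-1}(V^\circ)$. There $\pi$ is smooth. So $\omega$ is locally a regular multiple of $(dy_1\wedge\dots\wedge dy_r)^mX_a^{m_1}{X_b'}^{m_2}$ with regular $y_i$. The $\partial_i'$ preserve $\mathbb T_{\mathfrak q}$, and therefore $\iota(\Theta)\in\mathbb T_{\mathfrak q}$. As $\mathfrak q$ was arbitrary, $\iota(\Theta)\in\mathbb T$.

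The point $w'$ also extends to a point of $W$ with values in the valuation ring of the Gauss norm. Near its center express $\omega$ by means of \eqref{eq:log}. Every non-zero $y\in\Frac\mathbb T$ satisfies $\|\partial_i'y/y\|\le|c|^{-1}$. Hence $\|\iota(\Theta)\|\le|c|^{-rm}$. Evaluation at $u=0$ gives $|Q\Theta|\le|Q|\,|c|^{-rm}$. Now let $|c|\to1$.
\end{proof}

\subsection{End of the proof}
Fix a tuple $\boldsymbol\partial$ in $\D_j$ with $\det(\partial_ix_a)\ne0$. Then $\Theta(\boldsymbol\partial)\ne0$, because $w$ is generic. Remove the $r$ indices of this tuple from $I_*$, and redefine $n_*(\lambda)$ accordingly. Inequality \eqref{eq:Jensen} still holds, with a larger $C$.

Let $\lambda$ be limited, with $\nu:=n_*(\lambda)>0$. Let $\zeta_1,\dots,\zeta_\nu\in\D_j$ be the fields of the indices of $I_*$ over $\lambda$. Let $y_1,\dots,y_\nu\in\A_\lambda$ be the corresponding quotients $G_a/G_b$ in Definition \ref{def:family}(ii). Differentiating that condition gives
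\begin{equation}\label{eq:dual}
\partial_iy_b\equiv0,\qquad\zeta_{b'}y_b\equiv\eps^2\delta_{bb'}\qquad\text{modulo }(z-\lambda)\A_\lambda,
\end{equation}
and $\eps$ is a unit of $\A$.

Let $\mathcal O$ be a valuation ring of $\Frac\A$ dominating $\A_\lambda$, with valuation $v$. Represent each field $\partial\in\D_j$ by the vector $(\partial x_1,\dots,\partial x_r)$. Among the $\partial_i$ and $\zeta_b$ choose a tuple $\boldsymbol\partial'$ whose determinant has the least valuation. By Cramer's rule, it is a basis of the $\mathcal O$-module $\mathcal E$ generated by all the $\partial_i$ and $\zeta_b$.

Each $dy_b$ is a combination of $dx_1,\dots,dx_r$. By \eqref{eq:dual}, the forms $dy_b$ map $\mathcal E$ onto $\mathcal O^\nu$. So they are part of a basis of the dual module. In this basis, the matrix of $\boldsymbol\partial$ has $\nu$ rows divisible by $z-\lambda$. By \eqref{eq:Theta} and Lemma \ref{lem:integral},
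\begin{equation}\label{eq:order}
v(Q\Theta(\boldsymbol\partial)^n)\ge v(Q\Theta(\boldsymbol\partial')^n)+nm\nu\,v(z-\lambda)\ge nm\nu\,v(z-\lambda).
\end{equation}

Choose $n$ so large that $\Xi:=Q\Theta(\boldsymbol\partial)^n$ has degree less than $nm\alpha$. By Lemma \ref{lem:integral}, $\B[\Xi]$ is a finite $\B$-module. Hence there is $n'$ with $Q^{n'}\Xi^l\in\B$ for all $l$. For large $l$ we get
\[ 0\ne h:=Q^{n'}\Xi^l\in\A_k,\qquad k\le lnm\alpha. \]
An element of $\A$ with positive valuation is divisible by $z-\lambda$. Applying this repeatedly to \eqref{eq:order}, we see that $(z-\lambda)^{lnm\,n_*(\lambda)}$ divides $h$ for every limited $\lambda$. By \eqref{eq:Jensen} and Lemma \ref{lem:zeros}, $h=0$. This contradiction proves Proposition \ref{prop:bound}. \qed

\section{Very free curves: proofs of Theorem \ref{thm:lower} and Proposition \ref{prop:test}}

\subsection{Deformation of an elliptic curve}
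Here we follow the deformation argument of \cite{T-ETDS} and \cite[Section 4]{MT}.

\begin{proof}[Proof of Theorem \ref{thm:lower}]
Let $(U,p,u)$ be the test curve, and let $\wp$ be the Weierstrass function of $\Gauss$. Put $h=u\circ\wp$ and $e_1=2\deg(p\circ u)^*L$. On the torus $\C/\Gauss$, the bundle $E=h^*TU$ is a direct sum of positive line bundles, of total degree $\alpha e_1$.

On $\C$, each summand is a trivial bundle with norm $|s|e^{-\beta|z|^2/2}$ for some $\beta>0$. The operator
\[ (Pv)(z)=\frac1\pi\int\frac{e^{\beta(z-w)\bar w}}{z-w}\,v(w)\,dA(w) \]
is a right inverse of $\bar\partial$ and commutes with the action of the lattice. Its kernel has norm $e^{-\beta|z-w|^2/2}/(\pi|z-w|)$. So it is bounded for the supremum norm. By interior estimates it is also bounded from $C^{0,1/2}$ to $C^{1,1/2}$, where the H\"older norms are uniform over $\C$.

Give $U$ a K\"ahler metric from a smooth compactification. For a small section $\xi$ of $E$, transport $\bar\partial(\exp_h\xi)$ back to $E$ along geodesics. This defines a smooth equivariant map between the two H\"older spaces, whose derivative at $0$ is $\bar\partial$. By the implicit function theorem, each small bounded holomorphic section $\xi$ determines a unique small $v$ such that $g_\xi=\exp_h(\xi+Pv)$ is holomorphic. The derivative of $v$ at $\xi=0$ vanishes. Thus $\xi\mapsto g_\xi$ is equivariant, and it is bi-Lipschitz for the supremum distances on a small ball.

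Let $\mathcal Y$ be the compact set of holomorphic maps $\C\to U$ at uniform distance at most $\delta$ from $h$. Choose $z_1\in[0,1]^2$ such that $p$ is an immersion at $h(z_1)$ and $p(h(z_1))\notin Z$. For small $\delta$, no $p\circ g$ with $g\in\mathcal Y$ lies in $Z$, and $g\mapsto p\circ g$ is injective on $\mathcal Y$ by the identity theorem.

Let $\X_1$ consist of all translates of the curves $p\circ g$. It is compact and invariant, and its members have uniformly bounded derivatives. Stokes' theorem, applied to the geodesic homotopy from $g$ to $h$, gives $\rho(\X_1)=e_1$.

By Riemann--Roch, the holomorphic sections of $E$ with period lattice $n\Gauss$ form a space of real dimension $2\alpha e_1n^2$. For the corresponding maps $g_\xi$, the distance over $\C$ equals the distance over $[0,n]^2$. By compactness and lattice invariance, the inverse of $g\mapsto p\circ g$ has a modulus of continuity, for the distances over $[0,n]^2$, that is independent of $n$. Hence
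\[ \widim_\eps(\X_1,d_n)\ge2\alpha e_1n^2 \]
for some $\eps>0$ and all $n$. So $\dim(\X_1:\C)\ge2\alpha e_1$.

Replacing $f(z)$ by $f(sz)$ multiplies both invariants by $s^2$. For every small $s$ the result is a system of Brody curves.
\end{proof}

\subsection{Rational curves that compute the Fujita invariant}
We use the following results.

\smallskip
\noindent
(c) For each $t>0$, only finitely many numbers greater than $t$ occur as $a(Y)$ with $Y\subset\C P^N$ \cite{HL}; see also \cite[Proposition 3.1]{HJ}.

\smallskip
\noindent
(d) The smooth locus of a klt Fano variety contains a very free rational curve \cite{Xu}. For surfaces this is due to Keel--McKernan \cite{KM}, and for manifolds see \cite[Chapter V]{Kollar}.

\begin{proof}[Proof of Proposition \ref{prop:test}]
By (c), there is $Y\not\subset Z$ with $a(Y)=\bar a(X,Z)=:\alpha$. On a resolution $\tilde Y$ choose a klt boundary $\Delta\sim_{\mathbb R}\alpha L$. It is big, while $K_{\tilde Y}+\Delta$ is pseudo-effective and not big.

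By \cite{BCHM} and the base point free theorem, $(\tilde Y,\Delta)$ has a minimal model $(Y_1,\Delta_1)$ and a fibration $Y_1\to T$ with positive-dimensional fibers, such that $K_{Y_1}+\Delta_1$ is pulled back from $T$. Since $\Delta_1$ is big, $K_{Y_1}$ is not pseudo-effective over $T$. By \cite{BCHM} again, a $K_{Y_1}$-minimal model program over $T$ ends with a Mori fiber space $Y_2$. Its general fiber $F$ is a klt Fano variety, and $(K_{Y_2}+\Delta_2)|_F\equiv0$.

The inverse of $\tilde Y\dashrightarrow Y_2$ contracts no divisor. So it is an open immersion outside a subset of codimension at least two. Let $U$ be the part of $F$ outside this subset. Then $U$ is smooth, $F\setminus U$ has codimension at least two, and we obtain $p:U\to X$. This map is generically an immersion, and $p(U)\not\subset Z$. On complete curves in $U$, the class $-K_U$ has the same degree as $\alpha\,p^*L$.

Take a very free curve from (d). A general deformation of it lies in $U$ and passes through a general point \cite[II.3]{Kollar}. This is the required test curve. If $Y$ is smooth and $-K_Y\equiv\alpha L$, we can simply take $U=Y$.
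\end{proof}

\section{The index bound: proof of Theorem \ref{thm:index}}

A curve of large energy density may have obstructed deformations. We use the fact that its deformation space is analytic, of dimension at least the index. The following lemma turns dimension into entropy without any bound on the degree.

\begin{lemma}\label{lem:cover}
Fix $\kappa>0$. The following holds for all $\eps<\eps_0(\kappa)$ and $M\ge1/\kappa$. Let $A\ni0$ be a closed analytic subset of the unit polydisc in $\C^M$, of dimension at least $D$ at every point. Then at least $\eps^{-2(D-4\kappa M)}$ polydiscs of radius $\eps$ are needed to cover $A$.
\end{lemma}

\begin{proof}
We may assume that $s:=D-3\kappa M>\kappa M$. Suppose that $n<\eps^{-2(s-\kappa M)}$ polydiscs suffice, with centers $x^i$. Put
\[ q_i=|x-x^i|^2+M\eps^2,\qquad P=\sum_iq_i^{-s},\qquad b=\sum_{j=1}^M\frac{|x_j|^2}{1-|x_j|^2}. \]
On $A$ we have $(2M\eps^2)^{-s}\le P\le n(M\eps^2)^{-s}$. So $\log P$ varies by at most $3M|\log\eps|$ there. The function
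\[ u=\log P+3\kappa^{-1}|\log\eps|\,b \]
attains its minimum on $A$ at some $x^*$. Comparison with $0$ gives $b(x^*)\le\kappa M$. Fix the coordinates with $|x_j^*|^2\ge1/2$; there are at most $\kappa M$ of them. We obtain an irreducible germ $A'\subset A$ at $x^*$ of dimension $D'\ge D-\kappa M$.

On any $D'$-dimensional subspace, the trace of the Levi form of $q_i^{-s}$ is at most
\[ -s(D'-s-1)q_i^{-s-1}\le-\kappa^2M^2q_i^{-s-1}. \]
On $A$, the terms with $q_i\ge M\eps^\kappa$ contribute at most $n(M\eps^\kappa)^{-s}\le P/2$ to $P$, for small $\eps$. So along the regular part of $A'$ the trace of the Levi form of $u$ is at most
\[ -\tfrac12\kappa^2M\eps^{-\kappa}+C\kappa^{-1}M|\log\eps|<0. \]

Add a small multiple of $|x-x^*|^2$ to $u$ to make the minimum strict. Let $\chi\ge0$ be a non-increasing cut-off, such that $\chi(u)$ is positive at $x^*$ and has compact support in a small representative of $A'$. By Stokes' theorem,
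\[ \int_{A'}\chi(u)\,dd^cu\wedge(dd^c|x|^2)^{D'-1}=-\int_{A'}\chi'(u)\,du\wedge d^cu\wedge(dd^c|x|^2)^{D'-1}\ge0. \]
The left side is negative, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:index}]
Put $n=\dim X$ and fix $0<\theta<1$. Energy density can be computed on discs \cite{T-energy}. So for large $R$ there is $f\in\M(X)$ with
\[ |df|\le\theta,\qquad\int_{D_R}|df|^2\ge(\theta^2\rho(X)-o(1))\pi R^2. \]
Constants below may depend on $\theta$.

\emph{Step 1: boundary coordinates.} Along $|z|=R$, choose a unit vector $e_0(z)$ over $f(z)$. Complete it to a unitary frame $e_0,\dots,e_n$ of the tangent space of the cone over $X$. By parallel transport, with the holonomy spread along the circle, we may take the frame uniformly Lipschitz.

Convolve the dual linear forms, in arc length, with a Gaussian of small fixed width. This gives nearby linear forms $l_i(z)$ that are holomorphic on an annulus $||z|-R|<2c$ of fixed width. Let $\phi(z,\cdot)$ be the map $(l_1/l_0,\dots,l_n/l_0)$ minus its value at $f(z)$. These are charts of $X$ centered at $f(z)$, of uniform size and distortion.

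\emph{Step 2: an analytic space of discs.} Fix a small $\delta>0$. The maps $g:D_R\to X$ of class $C^{1/2}$ that are holomorphic inside form a complex Banach manifold \cite{Forstneric}. Let $A$ consist of those with $\max d(f,g)<\delta$ for which $\phi(z,g(z))$ on $|z|=R$ has no Fourier coefficients of positive order.

This condition is a holomorphic Fredholm equation. The kernel and cokernel of its linearization are $H^0$ and $H^1$ of the bundle on $\C P^1$ obtained by gluing $g^*TX$ to the trivial bundle by $d\phi$. By Chern--Weil theory this bundle has degree $\alpha\int_{D_R}|df|^2+O(R)$. So $A$ is a finite-dimensional analytic space, whose dimension at every point is at least
\[ D:=\alpha\int_{D_R}|df|^2-CR. \]

For $g\in A$, the function $\phi(z,g(z))$ extends to a bounded holomorphic function on $|z|>R$. So $g$ extends holomorphically to $D_{R+c}$. By the maximum principle, $\max_{D_{R+c}}d(g,g')\le C\max_{D_R}d(g,g')$ for $g,g'\in A$. Since $f\in A$, the Cauchy estimate gives $|dg|\le1$ on $D_R$ if $\delta$ is small. The argument of Lemma \ref{lem:sampling} gives
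\[ \max_{D_R}d(g,g')\le C\max_{\Gamma'\cap D_R}d(g,g') \]
for a fixed fine lattice $\Gamma'$.

Evaluate at the points $\lambda\in\Gamma'\cap D_R$, in unitary affine charts centered at $f(\lambda)$. This gives an injective holomorphic map $A\to\C^M$ with $M\le CR^2$. By Montel's theorem it is proper over a polydisc of fixed radius. By Remmert's theorem its image there is analytic. Lemma \ref{lem:cover} shows that at least $(C\eps)^{-2(D-4\kappa M)}$ sets of diameter $3\eps$ at the sample points are needed to cover $A$. This holds for every small fixed $\eps$ and all large $R$.

\emph{Step 3: from discs to entire curves.} Fix $\eps$ and $\ell$. By compactness there is $R_0$ with the following property. A holomorphic map to $X$ with $|dg|\le1$ on the $R_0$-neighborhood of a square of side $\ell$ is within $\eps$, on that square, of a member of $\M(X)$. Tile $D_{R-R_0}$ by such squares, leaving $O(R)$ sample points uncovered. We obtain
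\[ 2(D-4\kappa M)\log\frac1{C\eps}\le\frac{\pi R^2}{\ell^2}\log\#(\M(X),d_\ell,\eps)+O_{\eps,\ell}(R). \]
Divide by $\pi R^2$, and let $R\to\infty$ and then $\ell\to\infty$. Divide by $|\log\eps|$ and let $\eps\to0$. The result is
\[ \ldim(\M(X):\C)\ge2\alpha\theta^2\rho(X)-C\kappa. \]
Finally let $\kappa\to0$ and then $\theta\to1$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ADK} D. Abramovich, J. Denef, K. Karu, Weak toroidalization over non-closed fields, Manuscripta Math. 142 (2013).

\bibitem{AK} D. Abramovich, K. Karu, Weak semistable reduction in characteristic 0, Invent. Math. 139 (2000).

\bibitem{BM} V. Batyrev, Yu. Manin, Sur le nombre des points rationnels de hauteur born\'e des vari\'et\'es alg\'ebriques, Math. Ann. 286 (1990).

\bibitem{BCHM} C. Birkar, P. Cascini, C. Hacon, J. McKernan, Existence of minimal models for varieties of log general type, J. Amer. Math. Soc. 23 (2010).

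\bibitem{BMcQ} F. Bogomolov, M. McQuillan, Rational curves on foliated varieties, in: Foliation theory in algebraic geometry, Springer, 2016.

\bibitem{BGR} S. Bosch, U. G\"untzer, R. Remmert, Non-Archimedean analysis, Springer, 1984.

\bibitem{Bost} J.-B. Bost, Algebraic leaves of algebraic foliations over number fields, Publ. Math. IH\'ES 93 (2001).

\bibitem{BDPP} S. Boucksom, J.-P. Demailly, M. P\u aun, T. Peternell, The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension, J. Algebraic Geom. 22 (2013).

\bibitem{CP} F. Campana, M. P\u aun, Foliations with positive slopes and birational stability of orbifold cotangent bundles, Publ. Math. IH\'ES 129 (2019).

\bibitem{Druel} S. Druel, On foliations with nef anti-canonical bundle, Trans. Amer. Math. Soc. 369 (2017).

\bibitem{Forstneric} F. Forstneri\v c, Manifolds of holomorphic mappings from strongly pseudoconvex domains, Asian J. Math. 11 (2007).

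\bibitem{Gromov} M. Gromov, Topological invariants of dynamical systems and spaces of holomorphic maps: I, Math. Phys. Anal. Geom. 2 (1999).

\bibitem{HJ} C. Hacon, C. Jiang, On Fujita invariants of subvarieties of a uniruled variety, Algebr. Geom. 4 (2017).

\bibitem{HL} J. Han, Z. Li, On Fujita's conjecture for pseudo-effective thresholds, Math. Res. Lett. 27 (2020).

\bibitem{Hase-Liu} M. Hase-Liu, A higher genus circle method and an application to geometric Manin's conjecture, arXiv:2402.10498.

\bibitem{KM} S. Keel, J. McKernan, Rational curves on quasi-projective surfaces, Mem. Amer. Math. Soc. 140 (1999).

\bibitem{Kollar} J. Koll\'ar, Rational curves on algebraic varieties, Springer, 1996.

\bibitem{LRT} B. Lehmann, E. Riedl, S. Tanimoto, Non-free sections of Fano fibrations, arXiv:2301.01695.

\bibitem{LT} B. Lehmann, S. Tanimoto, Geometric Manin's conjecture and rational curves, Compos. Math. 155 (2019).

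\bibitem{LW} E. Lindenstrauss, B. Weiss, Mean topological dimension, Israel J. Math. 115 (2000).

\bibitem{MT} S. Matsuo, M. Tsukamoto, Brody curves and mean dimension, J. Amer. Math. Soc. 28 (2015); arXiv:1110.6014.

\bibitem{T-ETDS} M. Tsukamoto, Deformation of Brody curves and mean dimension, Ergodic Theory Dynam. Systems 29 (2009); arXiv:0712.0266.

\bibitem{T-energy} M. Tsukamoto, Remark on energy density of Brody curves, Proc. Japan Acad. Ser. A 88 (2012).

\bibitem{T-Inv} M. Tsukamoto, Mean dimension of the dynamical system of Brody curves, Invent. Math. 211 (2018).

\bibitem{T-rd} M. Tsukamoto, Rate distortion dimension of random Brody curves, arXiv:2403.11442.

\bibitem{Xu} Z. Xu, Free rational curves on singular Fano varieties, preprint, arXiv:2611.30137.

\bibitem{Yomdin} Y. Yomdin, Volume growth and entropy, Israel J. Math. 57 (1987).

\end{thebibliography}

\end{document}
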